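# Categorifying Hecke algebras with unequal parameters by noncommutative Soergel bimodules

Claude

*Autonomous unpublished manuscript*

**Abstract.** We categorify multiparameter Hecke algebras by bimodules over noncommutative algebras with twisted Demazure operators. The construction gives generic parameters for every finite and every affine Coxeter group. It works over ℂ unless there is a component of type $F_4$ or $\tilde F_4$. It also works over ℂ for all even Coxeter groups. A folding theorem for these categories contains the quasi-split theorem of Elias and Lusztig as its one-parameter complex case.

## 1. Introduction

Let $(W,S)$ be a Coxeter system with $S$ finite, and let $k$ be an algebraically closed field. A *colouring* is a partition of $S$ into colours such that $s,t$ have the same colour whenever $m_{st}$ is odd. Let $\Gamma$ be the free abelian group on the colours, and let $e_s\in\Gamma$ be the colour of $s$. Put $\mathbf L(w)=\sum e_{s_i}$ for any reduced word $s_1\cdots s_l$ of $w$.

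Write $X^\gamma$ for the basis of $\mathbb Z[\Gamma]$. The Hecke algebra $\mathcal H(W,\mathbf L)$ is the $\mathbb Z[\Gamma]$-algebra with basis $T_w$ and relations
$$T_xT_y=T_{xy}\ \text{ if }\ell(xy)=\ell(x)+\ell(y),\qquad (T_s+1)(T_s-X^{-\mathbf L(s)})=0 .$$
For the finest colouring this is the *generic* Hecke algebra. The algebra of any weight function $L$ is its specialization at $X^{e_s}=v^{2L(s)}$, with standard basis $H_w=v^{L(w)}T_w$.

### Previous results

Soergel [S] categorified the equal parameter case. For unequal parameters the following was known.

* **Folding.** Let $\sigma$ be a diagram automorphism. Elias [E, Theorem 5.4] and Lusztig [L1] showed, for real realizations, that the $\sigma$-weighted Grothendieck ring of Soergel bimodules is the Hecke algebra of $W^\sigma$ with weight function $\ell|_{W^\sigma}$. The indecomposables give its Kazhdan–Lusztig basis. This reaches only quasi-split parameters. Elias [E, §2.1] calls the non-quasi-split case a major open question. He singles out the embedding $I_2(m)\subset A_{m-1}$, which has weights $(n,n-1)$ when $m=2n$.
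* **Character sheaves.** Lusztig [L2] realizes certain further Hecke algebras, with particular parameter values, by parabolic character sheaves.
* **Special characteristic.** The strongest result for generic parameters is due to Antor and Elias [AE]. They categorify $\mathcal H(W,\mathbf L)$ in characteristic $p$, provided every finite $m_{st}$ between different colours has the form $2p^j$. This covers irreducible finite and affine Weyl groups, in characteristic 2 or 3. In characteristic zero it allows only $m_{st}\in\{2,\infty\}$ between different colours. For $I_2(12)$ it gives only equal parameters, in every characteristic.

### New results

Call $s\in S$ *solitary* if no other generator has its colour. Let $\Phi_n$ be the $n$th cyclotomic polynomial.

**Definition.** A colouring is *$k$-admissible* if there are $q_s\in k^\times$, with $q_s=1$ for non-solitary $s$, such that the following holds. Whenever $s,t$ have different colours and $m_{st}=2n$ with $2\le n<\infty$, either

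1. $\Phi_n(q_sq_t)=0$ in $k$, or
2. $s$ and $t$ are both solitary and $q_s=q_t=-1$.

Taking all $q_s=1$ gives exactly the range of [AE].

**Theorem A.** *For every $k$-admissible colouring there is a rigid, Hom-finite, Krull–Schmidt monoidal category $\mathcal C$ of graded bimodules, with shift functors $\langle\gamma\rangle$ for $\gamma\in\Gamma$, such that:*

1. *Its indecomposables are pairwise non-isomorphic objects $B_w\langle\gamma\rangle$, for $w\in W$ and $\gamma\in\Gamma$.*
2. *An explicit character map is a $\mathbb Z[\Gamma]$-algebra isomorphism $\operatorname{ch}:K_0(\mathcal C)\to\mathcal H(W,\mathbf L)$ from the split Grothendieck ring. It satisfies*
$$\operatorname{ch}B_w\in X^{\mathbf L(w)}T_w+\sum_{y<w}\mathbb N[\Gamma]\,T_y .$$
3. *If $k=\mathbb C$ and all $|q_s|=1$, then $X^{-\mathbf L(w)/2}\operatorname{ch}B_w$ is bar-invariant.*

In particular, $\mathcal H(W,\mathbf L)$ and all its specializations $\mathcal H(W,L)$ have a triangular basis with nonnegative structure constants.

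**Corollary.** *Theorem A categorifies the generic Hecke algebra in each of these cases.*

* (a) *For any $k$: every Coxeter group with all $m_{st}$ ($s\ne t$) even or infinite.*
* (b) *For any $k$: every Coxeter graph obtained by attaching leaves, with even or infinite labels, to a graph whose generators are all conjugate.*
* (c) *For any $k$: every finite or affine Coxeter group with no component $F_4$ or $\tilde F_4$.*
* (d) *In characteristic 2: every finite or affine Coxeter group.*

*Proof.* For (a), take all $q_s=-1$. For (b), let $q_t$ be a root of $\Phi_n$ when $t$ is a leaf with label $2n$, and let all other $q_s$ be 1. Admissibility is preserved by disjoint unions, and every irreducible group in (c) falls under (b). For (d), use $q_s=1$ on components $F_4$ and $\tilde F_4$, since $\Phi_2(1)=0$. ∎

This includes Elias's dihedral examples, and types $B_n,\tilde B_n,\tilde C_n,G_2,\tilde G_2$ with arbitrary parameters over ℂ. It also includes, for example, the hyperbolic group with linear diagram $[4,3,6]$ with all three parameters independent.

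**Theorem B.** *In the setting of Theorem A, let $\sigma$ be an automorphism of $(W,S)$ preserving each colour, whose order $N$ is invertible in $k$. Then the $\sigma$-weighted Grothendieck ring $K_\sigma(\mathcal C)$ has a basis $[B_w,+1]$, $w\in W^\sigma$, and*
$$K_\sigma(\mathcal C)\cong\mathbb C\otimes\mathcal H(W^\sigma,\mathbf L|_{W^\sigma}).$$
*For one colour, $k=\mathbb C$ and all $q_s=1$, this is the based ring of* [E, Theorem 5.4].

**Limitations.** We do not treat every Coxeter group. For example, the two-colouring of the triangle group $(3,4,6)$ is never admissible. The basis in Theorem A is in general not the Kazhdan–Lusztig basis. No split categorification can give that basis in general, because its structure constants can be negative.

**Method and credit.** Our shift functor also twists the right action by an automorphism. This replaces the ordinary binomial coefficients behind the condition $m_{st}=2p^j$ by Gaussian ones. Section 3 adapts Libedinsky's light leaves [Li]. The algebra of Section 4 combines the dual nil-Hecke ring of Kostant and Kumar [KK] with Rosso's quantum shuffles [R]. Its signed braid relations were suggested by the Nichols algebra of type $\mathfrak{sl}(2|1)$ and by the extended nilHecke algebra of Naisse and Vaz [NV].

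## 2. Demazure algebras

Fix a bicharacter $\chi:\Gamma\times\Gamma\to k^\times$. On any $\Gamma$-graded space put $\theta_\gamma(m)=\chi(\gamma,\deg m)\,m$, and write $\theta_s=\theta_{e_s}$. The *length* of a homogeneous element is the sum of the coordinates of its degree. The symbol $\doteq$ means equality up to a nonzero scalar.

**Definition.** A *Demazure algebra* is a $\Gamma$-graded $k$-algebra $A$ with linear operators $\partial_s$ of degree $-e_s$ such that:

* **(D1)** $\partial_s^2=0$, and $\partial_s(afb)=a\,\partial_s(f)\,\theta_s(b)$ for $f\in A$ and $a,b\in A^s:=\ker\partial_s$.
* **(D2)** The $\partial_s$ satisfy the braid relations up to nonzero scalars.
* **(D3)** $A$ has a basis $\xi_w$ ($w\in W$) with $\deg\xi_w=\mathbf L(w)$ and $\xi_1=1$. Moreover $\partial_s\xi_w\doteq\xi_{ws}$ if $ws<w$, and $\partial_s\xi_w=0$ otherwise.

Sections 2 and 3 prove parts 1 and 2 of Theorem A for any Demazure algebra. Section 4 constructs one.

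Composing along a reduced word defines $\partial_w$ up to a scalar, and non-reduced words give zero. By (D3),
$$\partial_y\xi_y\doteq1,\qquad \partial_y\xi_{y'}=0\quad\text{if }y\ne y'\text{ and }\ell(y)\ge\ell(y').\tag{1}$$

### The category

For a graded $A$-bimodule $M$, let $M\langle\gamma\rangle$ be the same left module, with degrees raised by $\gamma$ and with right action $m\cdot f=m\,\theta_\gamma(f)$. Write $MM'=M\otimes_AM'$. Then $M(M'\langle\gamma\rangle)=(MM')\langle\gamma\rangle$. The map $m\otimes m'\mapsto m\otimes\theta_\gamma m'$ is an isomorphism $M\langle\gamma\rangle M'\cong(MM')\langle\gamma\rangle$.

A *morphism of degree $\gamma$* from $M$ to $M'$ is a degree-preserving bimodule map $\phi:M\langle\gamma\rangle\to M'$. Thus $\phi$ is left linear and $\phi(mf)=\phi(m)\theta_\gamma^{-1}(f)$. Such morphisms compose. They tensor with identities by
$$(1\otimes\phi)(n\otimes m)=n\otimes\phi(m),\qquad(\phi\otimes1)(m\otimes n)=\phi(m)\otimes\theta_\gamma^{-1}(n).$$

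For $I\subset S$ with $W_I$ finite, let $w_I$ be the longest element. Put
$$A^I=\bigcap_{s\in I}A^s,\qquad \partial_I=\partial_{w_I},\qquad B_I=A\otimes_{A^I}A .$$
Write $B_s=B_{\{s\}}$. For a word $\underline s=(s_1,\dots,s_l)$, the *Bott–Samelson bimodule* is $B_{\underline s}=B_{s_1}\cdots B_{s_l}$. Its degree zero part is spanned by $\mathbf 1=1\otimes\cdots\otimes1$.

Let $\mathcal C$ consist of the direct summands of finite sums of shifts of Bott–Samelson bimodules, with degree-preserving maps. Its objects are finitely generated left modules, so $\mathcal C$ is Hom-finite and Krull–Schmidt. Set $X^\gamma[M]=[M\langle\gamma\rangle]$ in $K_0(\mathcal C)$.

**Lemma 1.** *Let $W_I$ be finite.*

* (a) *The $\xi_y$, $y\in W_I$, form a basis of $A$ as a left and as a right $A^I$-module. For any right $A$-module $U$, the following map is bijective:*
$$U\otimes_{A^I}A\to\bigoplus_{y\in W_I}U,\qquad m\otimes f\mapsto(m\,\partial_yf)_y .\tag{2}$$
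* (b) *For a reduced word $\underline w$ of $w_I$, the map $\iota:B_I\to B_{\underline w}$, $f\otimes g\mapsto f\mathbf 1g$, is a split injection of graded bimodules.*
* (c) *For reduced words $\underline w,\underline w'$ of the same element of $W$, there is a degree zero morphism $B_{\underline w}\to B_{\underline w'}$ with $\mathbf 1\mapsto\mathbf 1$.*
* (d) *There is a morphism $\eta_s:A\to B_s$ of degree $e_s$ that is a split injection of left modules.*
* (e) *$B_s\langle-e_s\rangle$ is dual to $B_s$ on both sides. Hence $\mathcal C$ is rigid.*

*Proof.* (a) Given $f\ne0$, choose $y\in W_I$ of maximal length with $\partial_yf\ne0$. Then $\partial_yf\in A^I$. By (D1) and (1), subtracting a suitable element of $A^I\xi_y$ from $f$ kills $\partial_yf$. It changes no other $\partial_{y'}f$ with $y'\in W_I$ and $\ell(y')\ge\ell(y)$. Induction gives spanning, and the same triangularity gives independence. The argument for $\xi_yA^I$ is identical. The map (2) is triangular on $\bigoplus U\otimes\xi_y$, again by (1).

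(b) Let $E_I$ be the space of linear maps $h:A\to A$ with $h(gb)=h(g)\theta_{\mathbf L(w_I)}(b)$ for $b\in A^I$. It is a bimodule via $(fhf')(g)=f\,h(f'g)$. Define a bimodule map
$$\Lambda:B_I\to E_I,\qquad\Lambda(f\otimes f')(g)=f\,\partial_I(f'g).$$
We claim that $\Lambda$ is bijective. For homogeneous $f,g$, (D1) gives $\partial_s(\partial_sf\cdot g)\doteq\partial_s(f\,\partial_sg)$. For $s\in I$ we have $\partial_I\doteq\partial_{w_Is}\partial_s$, so $\partial_I(\partial_sf\cdot g)\doteq\partial_I(f\,\partial_sg)$. Since $\xi_{w_Iy}\doteq\partial_{y^{-1}}\xi_{w_I}$, it follows that
$$\partial_I(\xi_{w_Iy}\,\xi_{y'})\doteq\partial_I(\xi_{w_I}\,\partial_y\xi_{y'})\qquad(y,y'\in W_I).$$
By (1), this matrix is triangular with nonzero scalars on the diagonal. By (a), $B_I$ is free as a left module on the $1\otimes\xi_{w_Iy}$, and evaluation at the $\xi_{y'}$ identifies $E_I$ with $A^{|W_I|}$. The matrix above is the matrix of $\Lambda$, which proves the claim.

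For $\underline w=(s_1,\dots,s_l)$, define a bimodule map $\Lambda':B_{\underline w}\to E_I$ by
$$\Lambda'(f_0\otimes\cdots\otimes f_l)(g)=f_0\,\partial_{s_1}\big(f_1\,\partial_{s_2}(\cdots\partial_{s_l}(f_lg))\big).$$
Then $\Lambda'\iota\doteq\Lambda$, so a multiple of $\Lambda^{-1}\Lambda'$ is a degree zero retraction of $\iota$.

(c) For one braid move, compose a retraction and an inclusion from (b). Any two reduced words are related by braid moves.

(d) Take $I=\{s\}$ and $c=\Lambda^{-1}(\theta_s)$. Then $\deg c=e_s$ and $cf=\theta_s(f)c$. Put $\eta_s(f)=fc$. The map $m\mapsto\Lambda(m)(1)$ is a left linear retraction.

(e) $B_s$ is a free right module of finite rank, and its dual is $\operatorname{Hom}_{-A^s}(A,A)$. The map $m\mapsto\Lambda(m)\circ\theta_s^{-1}$ identifies this with $B_s\langle-e_s\rangle$. Shifting shows that $B_s$ is in turn the dual of $B_s\langle-e_s\rangle$. ∎

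For a reduced word $\underline w$, decompose $B_{\underline w}$ into indecomposables and let $B_w$ be the summand containing $\mathbf 1$. An endomorphism of $B_w$ that is nonzero on $\mathbf 1$ is not nilpotent, so it is invertible. By Lemma 1(c), $B_w$ therefore depends only on $w$ up to isomorphism.

## 3. The categorification theorem

For $M\in\mathcal C$, put $\bar M=k\otimes_AM$. This is a finite-dimensional graded right $A$-module, and $\overline{MB_I}=\bar M\otimes_{A^I}A$. We use the same letter for a morphism and the map it induces on these modules.

For a reduced word $\underline w$ we have, in $\bar B_{\underline w}$,
$$\mathbf 1\xi_y\ne0\iff y\le w.\tag{3}$$
Indeed, by (2), the element $m\otimes\xi_y$ of $\bar M\otimes_{A^s}A$ is nonzero exactly when $m\xi_y\ne0$, or when $ys<y$ and $m\xi_{ys}\ne0$. So (3) follows by induction from the subword property.

The graded dimension of $\bar B_{\underline w}$ is $\prod(1+X^{e_{s_i}})$. Its part of maximal length is therefore the line spanned by $\mathbf 1\xi_w$.

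**Lemma 2.** *Let $B=B_{\underline s}$ for a word of length $l$. There are $2^l$ triples $(w_i,\phi_i,\psi_i)$ with the following properties. Each $w_i\in W$ has a reduced word $\underline w_i$, and $\phi_i:B_{\underline w_i}\to B$ and $\psi_i:B\to B_{\underline w_i}$ are homogeneous morphisms. Put*
$$m_i=\phi_i(\mathbf 1)\in\bar B,\qquad\beta_i(m)=\text{the coefficient of }\mathbf 1\text{ in }\psi_i(m)\quad(m\in\bar B).$$
*Then for each $w$, the families $\{m_i\xi_w:w_i=w\}$ and $\{\beta_i:w_i=w\}$ are linearly independent.*

*Proof.* For the empty word take identity maps. We now pass from $B$ to $BB_s$. Besides $\eta_s$ and the multiplication $\mu:B_s\to A$, we use
$$\Delta:B_s\to B_sB_s,\quad f\otimes h\mapsto f\otimes1\otimes h,$$
$$\nabla:B_sB_s\to B_s,\quad f\otimes g\otimes h\mapsto f\,\partial_s(g)\otimes\theta_s(h).$$
The first has degree $0$. By (D1), the second is a morphism of degree $-e_s$.

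Fix $x<xs$ and a reduced word $\underline x$. Consider the indices with $w_i\in\{x,xs\}$. By Lemma 1(c), we may assume that $\underline w_i$ is $\underline x$ or $\underline xs$, without changing $m_i$ or $\beta_i$. Define morphisms between $B_{\underline xs}$ and $BB_s$ by
$$\phi_i^+=\phi_i\otimes1,\qquad\psi_i^+=\psi_i\otimes1\qquad\text{if }w_i=x,$$
$$\phi_i^+=(\phi_i\otimes1)(1\otimes\Delta),\qquad\psi_i^+=(1\otimes\nabla)(\psi_i\otimes1)\qquad\text{if }w_i=xs.$$
Put $\phi_i^-=\phi_i^+(1\otimes\eta_s)$ and $\psi_i^-=(1\otimes\mu)\psi_i^+$. The new triples are $(xs,\phi_i^+,\psi_i^+)$ and $(x,\phi_i^-,\psi_i^-)$.

*The vectors.* In both cases $\phi_i^+(\mathbf 1)=m_i\otimes1$. By Lemma 1(d), the map $1\otimes\eta_s:\bar B_{\underline x}\to\bar B_{\underline xs}$ is injective. For degree reasons it sends $\mathbf 1\xi_x$ to a nonzero multiple of $\mathbf 1\xi_{xs}$. Hence
$$\phi_i^-(\mathbf 1)\xi_x\doteq\phi_i^+(\mathbf 1)\xi_{xs}=m_i\otimes\xi_{xs}.\tag{4}$$
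Under (2), this vector corresponds to $(m_i\xi_{xs},\,m_i\xi_x)$, up to a scalar in the second entry. The first entries vanish for $w_i=x$ by (3), and they are independent for $w_i=xs$. The second entries are independent for $w_i=x$. So the vectors (4) are independent.

*The functionals.* The map $1\otimes\mu$ has degree zero and preserves $\mathbf 1$, so $\beta_i^-=\beta_i^+$. If $w_i=x$, then
$$\beta_i^+(m\otimes1)=\beta_i(m),\qquad\beta_i^+(m\xi_s\otimes1)=0 .$$
If $w_i=xs$, only the degree zero part of $\psi_i(m)$ contributes to $\beta_i^+(m\xi_s\otimes1)$. Since $\nabla(1\otimes\xi_s\otimes1)\doteq\mathbf 1$, we get $\beta_i^+(m\xi_s\otimes1)=c_i\beta_i(m)$ for a constant $c_i\ne0$. Evaluating a linear relation first on all $m\xi_s\otimes1$ and then on all $m\otimes1$ proves independence. ∎

### Characters

For a Bruhat lower set $\Omega\subset W$, put
$$\bar M_\Omega=\{m\in\bar M: m\xi_y=0\text{ for all }y\notin\Omega\}.$$
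Write $\bar M_{\le n}$ for this space when $\Omega=\{y:\ell(y)\le n\}$. Define
$$V_w(M)=\bar M_{\le\ell(w)}\,\xi_w\subset\bar M,\qquad\operatorname{ch}M=\sum_w\operatorname{gdim}V_w(M)\,T_w .$$
These constructions respect direct sums and shifts.

Let $B$ be as in Lemma 2. By (3), $m_i\xi_y=0$ unless $y\le w_i$. In a nontrivial combination of the $m_i$, choose a label $w$ of maximal length that occurs. Multiplying by $\xi_w$ gives a nonzero vector, by Lemma 2. Since $\dim\bar B=2^l$, we conclude:
$$\{m_i:w_i\in\Omega\}\text{ is a basis of }\bar B_\Omega,\qquad\{m_i\xi_w:w_i=w\}\text{ is a basis of }V_w(B).\tag{5}$$
In particular, $m\mapsto(m\xi_w)_w$ identifies $\bar M_{\le n}/\bar M_{\le n-1}$ with $\bigoplus_{\ell(w)=n}V_w(M)$. This holds for Bott–Samelson bimodules, and so by additivity for all $M\in\mathcal C$. Thus
$$\sum_w\dim V_w(M)=\dim\bar M.\tag{6}$$

By (4) and (5), for $x<xs$,
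$$V_x(BB_s)=V_{xs}(BB_s),\quad\text{of graded dimension }X^{e_s}\operatorname{gdim}V_x(B)+\operatorname{gdim}V_{xs}(B).\tag{7}$$
Since $T_s(1+T_s)=X^{-e_s}(1+T_s)$, this gives
$$\operatorname{ch}B_{\underline s}=\prod_iX^{e_{s_i}}(1+T_{s_i}).\tag{8}$$

**Lemma 3.** *Let $B$ be as in Lemma 2, and let $\varepsilon$ be a degree zero idempotent of $B$. Let $m\in\bar B_{\le\ell(w)}$. Let $\lambda$ be a linear functional on $\bar B$ that vanishes on $\bar B\xi_y$ whenever $\ell(y)>\ell(w)$. Suppose $\lambda(\varepsilon m\xi_w)\ne0$. Then there are $i,j$ with $w_i=w_j=w$ and $\psi_j\varepsilon\phi_i(\mathbf 1)\doteq\mathbf 1$. Consequently a shift of $B_w$ is a summand of $\varepsilon B$.*

*Proof.* Let $\lambda_j(m')$ be the coefficient of $\mathbf 1\xi_{w_j}$ in $\psi_j(m')$. Suppose $\ell(y)\ge\ell(w_j)$. By (3) and degrees, the functional $m'\mapsto\lambda_j(m'\xi_y)$ is zero unless $y=w_j$. For $y=w_j$ it is a nonzero multiple of $\beta_j$. The argument for (5) now shows that the $\lambda_j$ form a basis of the dual of $\bar B$, and that $\lambda$ is a combination of those with $\ell(w_j)\le\ell(w)$.

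Expanding $m$ and $\lambda$, we find $i,j$ with $\ell(w_i),\ell(w_j)\le\ell(w)$ and $\lambda_j(\varepsilon m_i\xi_w)\ne0$. This forces $w_i=w_j=w$ and $\beta_j(\varepsilon m_i)\ne0$. So $\psi_j\varepsilon\phi_i$ has degree zero and is nonzero on $\mathbf 1$. It induces an automorphism of $B_w$ that factors through a shift of $\varepsilon B$. ∎

**Proof of Theorem A, parts 1 and 2.** Let $M=\varepsilon B$ be indecomposable. Choose $w$ of maximal length with $\bar M\xi_w\ne0$. Choose $m\in\bar M$ and a functional $\lambda=\lambda\varepsilon$ with $\lambda(m\xi_w)\ne0$. By Lemma 3, $M$ is a shift of $B_w$.

For reduced $\underline w$, (8) shows that $\operatorname{ch}B_{\underline w}$ is $X^{\mathbf L(w)}T_w$ plus multiples of $T_y$ with $y<w$. The line $V_w(B_{\underline w})=k\,\mathbf 1\xi_w$ lies in $\bar B_w$. This gives the stated form of $\operatorname{ch}B_w$. Hence the $B_w\langle\gamma\rangle$ are pairwise non-isomorphic and $\operatorname{ch}$ is bijective.

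The other summands of $B_{\underline w}$ are shifts of $B_y$ with $y<w$. So Bott–Samelson classes span $K_0(\mathcal C)$, and (8) shows that $\operatorname{ch}$ is multiplicative. ∎

## 4. Construction of a Demazure algebra

Fix admissible scalars $q_s$. Call a pair of generators *exceptional* if they have different colours, $m_{st}=2n$ with $2\le n<\infty$, and condition 1 fails. Both generators are then solitary, and $q_s=q_t=-1$.

Define $\chi$ by its values $q_{st}=\chi(e_s,e_t)$:

* If $s,t$ have the same colour, put $q_{st}=q_s$.
* Order each exceptional pair as $(s,t)$. Let $q_{st}$ be a root of $\Phi_n$, and put $q_{ts}=1$.
* In all other cases put $q_{st}=1$.

Fix a ring homomorphism from the algebraic integers to $k$. Put $c_{ss}=1+q_s$. For $s\ne t$, put $c_{ts}=-2\cos(\pi/m_{st})$ if the colours agree, and $c_{ts}=0$ otherwise.

Let $\Sigma$ be the $\Gamma$-graded vector space with basis the words in $S$, and write $1$ for the empty word. Let $\partial_s$ delete a final letter $s$ and kill all other words. An element $f$ of positive length is determined by the elements $\partial_sf$, and these may be prescribed freely.

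Put $\alpha_s=\sum_tc_{ts}\,t\in\Sigma$, which has degree $e_s$. For all $s,t$,
$$\partial_t\theta_s=q_{st}\theta_s\partial_t,\qquad(1-q_{st}q_{ts})\,\alpha_s=c_{ts}(1-q_{st})\,\alpha_t.\tag{9}$$
The second identity is immediate if $s=t$, or if $q_{st}=q_{ts}=1$. For an exceptional pair it holds because $\alpha_s=\alpha_t=0$.

Define a graded product on $\Sigma$ with unit $1$, by induction on total length:
$$\partial_s(fg)=f\,\partial_sg+\partial_sf\cdot\pi_s(g),\qquad\pi_s(g)=\theta_s(g)-\alpha_s\,\partial_sg.\tag{10}$$

**Lemma 4.** *For all $f,g,h\in\Sigma$:*

* (a) $(fg)h=f(gh)$.
* (b) $\alpha_sf=\theta_s(f)\alpha_s$.
* (c) $\pi_s(fg)=\pi_s(f)\pi_s(g)$.

*Proof.* Induct on the total length of each identity. We may assume $f,g,h$ have positive length.

(a) By (10),
$$\partial_s((fg)h)=(fg)\partial_sh+(f\,\partial_sg+\partial_sf\,\pi_sg)\pi_sh,$$
$$\partial_s(f(gh))=f(g\,\partial_sh+\partial_sg\,\pi_sh)+\partial_sf\,\pi_s(gh).$$
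These agree by (a) and (c) in smaller length.

(b) By (9) and (10),
$$\partial_t(\alpha_sf)=c_{ts}\theta_tf+(\alpha_s-c_{ts}\alpha_t)\partial_tf,$$
$$\partial_t(\theta_s(f)\alpha_s)=c_{ts}\theta_sf+q_{st}\,\theta_s(\partial_tf)(q_{ts}\alpha_s-c_{ts}\alpha_t).$$
If $c_{ts}\ne0$, then $\theta_s=\theta_t$. By (b) in smaller length, the difference is therefore
$$\big[(1-q_{st}q_{ts})\alpha_s-c_{ts}(1-q_{st})\alpha_t\big]\partial_tf,$$
which vanishes by (9).

(c) Using (a) and (b), now known up to the current length,
$$\pi_s(fg)=\theta_sf\,\theta_sg-\theta_sf\,\alpha_s\partial_sg-\alpha_s\partial_sf\,\pi_sg=\pi_sf\,\pi_sg.\qquad∎$$

### The relations

Let $\mathsf N$ be the algebra on generators $D_s$ with relations $D_s^2=0$ and, for finite $m_{st}$, a relation $r_{st}=0$. If $s,t$ have the same colour, this is the usual braid relation. If their colours differ and $m_{st}=2n$, put
$$r_{st}=(D_sD_t-D_tD_s)^n\equiv(D_sD_t)^n+(-1)^n(D_tD_s)^n\pmod{D_s^2,\,D_t^2}.$$
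So a braid move carries the sign $-1$ exactly when it involves two colours and $4\mid m_{st}$.

**Lemma 5.** *Choosing one reduced word for each $w\in W$ gives a basis $D_w$ of $\mathsf N$.*

*Proof.* By Tits's solution of the word problem, non-reduced words vanish in $\mathsf N$, and the reduced words of $w$ are connected by braid moves. It remains to show that the signs along a closed chain of braid moves have product 1.

A reduced word orders the inversion roots of $w$ in the real geometric representation. A braid move reverses a consecutive block, which consists of all the positive roots in some plane. Its sign depends only on the number and colours of the roots in that plane. The order within any other plane is unchanged, since two planes share at most one positive root. So a closed chain uses each plane an even number of times. ∎

Pair $D_{s_1}\cdots D_{s_l}$ with $f\in\Sigma$ by taking the constant term of $\partial_{s_1}\cdots\partial_{s_l}f$. This identifies $\Sigma$ with the graded dual of the free algebra. Let $A\subset\Sigma$ be the graded dual of $\mathsf N$, with dual basis $\xi_w$. Thus $\xi_w$ is a signed sum of the reduced words of $w$.

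An element $f$ lies in $A$ exactly when all $\partial_sf$ lie in $A$ and every defining relation, evaluated at the $\partial_s$, kills $f$.

**Proposition 6.** *$A$ is a subalgebra of $\Sigma$, and it is a Demazure algebra.*

*Proof.* Once $A$ is a subalgebra, (D1) follows from (10), and (D2) and (D3) hold by construction.

Let $f,g\in A$. The space $A$ contains $1$ and the $\alpha_s$, and it is stable under the $\partial_s$ and $\theta_s$. By (10) and induction on total length, $\partial_s(fg)\in A$. So it suffices to show that each relation kills $fg$.

**Quadratic relations.** By (10),
$$\partial_s^2(fg)=f\,\partial_s^2g+\partial_sf\,(\pi_s\partial_s+\partial_s\pi_s)g+\partial_s^2f\,\pi_s^2g.$$
If $\partial_s^2g=0$, then $\pi_s\partial_sg=\theta_s\partial_sg$ and $\partial_s\pi_sg=(q_s-c_{ss})\theta_s\partial_sg=-\theta_s\partial_sg$. Hence $\partial_s^2(fg)=0$.

The same argument shows that the larger space $A^\circ$, defined by the quadratic relations alone, is a subalgebra. The following operator calculations take place on $A^\circ$.

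Fix $s\ne t$ with $m_{st}$ finite. Write
$$a=\partial_s,\qquad b=\partial_t,\qquad u=ab-ba.$$
Since $a^2=b^2=0$, the operator $u$ anticommutes with $a$ and $b$. We will use this consequence of the Gaussian binomial theorem:
$$\text{if }YY'=\zeta Y'Y\text{ and }\Phi_n(\zeta)=0,\text{ then }(Y+Y')^n=Y^n+Y'^n.\tag{11}$$
It holds in every characteristic, because $\Phi_n(x)$ divides $\binom nj_x$ in $\mathbb Z[x]$ for $0<j<n$.

**Different colours, not exceptional.** Here $q_{st}=q_{ts}=1$ and $m_{st}=2n$. Let $\alpha_s,\alpha_t$ also denote left multiplications. Then $\theta_s$ and $\alpha_s$ commute with $b,\theta_t,\alpha_t$, and
$$a\alpha_s=(1+q_s)\theta_s-q_s\alpha_sa.$$
The same holds with $s,t$ exchanged. It follows that
$$[\pi_s,b]=-\alpha_su,\qquad[a,\pi_t]=-\alpha_tu,\qquad[\pi_s,\pi_t]=\alpha_s\alpha_tu.$$
Applying (10) twice gives
$$u(fg)=f\,ug+af\cdot[\pi_s,b]g+bf\cdot[a,\pi_t]g+abf\cdot\pi_s\pi_tg-baf\cdot\pi_t\pi_sg.\tag{12}$$
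Let $\rho_s=\alpha_s\theta_s^{-1}$, which is right multiplication by $\alpha_s$. Then (12) becomes
$$u(fg)=Pf\cdot ug+uf\cdot Qg,\qquad P=1-\rho_sa-\rho_tb+\rho_t\rho_sba,\quad Q=\pi_s\pi_t.$$
We have $u\theta_s=q_s\theta_su$ and $u\alpha_s=[a\alpha_s,b]=-q_s\alpha_su$. Hence $u\rho_s=-\rho_su$ and $u\pi_s=q_s\pi_su$, and likewise for $t$. Therefore
$$uP=Pu,\qquad uQ=q_sq_t\,Qu.$$
Now apply (11) to $Y=P\otimes u$ and $Y'=u\otimes Q$, with $\zeta=q_sq_t$. No condition is needed when $n=1$. We obtain
$$u^n(fg)=P^nf\cdot u^ng+u^nf\cdot Q^ng=0 .$$

**An exceptional pair.** Here $\pi_s=\theta_s$, $\pi_t=\theta_t$, $q_{ts}=1$, and $\zeta=q_{st}$ is a root of $\Phi_n$. By (12), $u(fg)$ is obtained by applying $Y_1+Y_2+Y_3$ to $f\otimes g$ and multiplying, where
$$Y_1=1\otimes u,\qquad Y_2=(1-\zeta)\,a\otimes\theta_sb,\qquad Y_3=u\otimes\theta_s\theta_t.$$
By (9),
$$u\theta_s=-\zeta\theta_su,\qquad u\theta_t=-\theta_tu,\qquad b\theta_s\theta_t=-\zeta\theta_s\theta_tb.$$
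Hence $Y_iY_j=\zeta Y_jY_i$ for $i<j$. Also $Y_2^2=0$ and $n\ge2$. Applying (11) twice gives $(Y_1+Y_2+Y_3)^n=Y_1^n+Y_3^n$, so $u^n(fg)=0$.

**The same colour.** Now $\theta_s=\theta_t=1$, and $\alpha_s,\alpha_t$ are central. So (10) is the classical Leibniz rule. Iterating it, and using the relations on $f$ and $g$, gives
$$r_{st}(fg)=\sum_{x,y\in W_{\{s,t\}}}p_{x,y}(\alpha_s,\alpha_t)\,\partial_xf\,\partial_yg.$$
Here the $p_{x,y}$ are universal polynomials over $\mathbb Z[2\cos(\pi/m_{st})]$.

The same formula holds in the real polynomial ring of the geometric representation of $W_{\{s,t\}}$. There the Demazure operators satisfy the braid relation, and the $\partial_x$ are linearly independent over the polynomial ring [H, Ch. IV]. Hence every $p_{x,y}$ is zero. ∎

**Proof of Theorem A, part 3.** Let $*$ be the antilinear map of $\Sigma$ that multiplies the word $s_1\cdots s_l$ by $\prod_{i<j}q_{s_js_i}$. A braid move in one colour preserves this scalar. A braid move in two colours multiplies it by $(q_{st}/q_{ts})^{\pm n}=1$. So $*$ preserves $A$ and each $A^s$. Moreover
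$$\partial_s(f^*)=(\theta_s^{-1}\partial_sf)^*,\qquad(\theta_\gamma f)^*=\theta_\gamma^{-1}f^*,\qquad\alpha_s^*=q_s^{-1}\alpha_s.$$
By (10) and induction on length,
$$\partial_s((gf)^*)=f^*\partial_sg^*+\partial_sf^*\,\theta_sg^*-\partial_sf^*\,\alpha_s\,\partial_sg^*=\partial_s(f^*g^*).$$
So $*$ is an antilinear anti-automorphism.

Exchanging the two sides of a bimodule through $*$ reverses tensor products, and it fixes $B_s$ and $A\langle\gamma\rangle$ up to isomorphism. Compose this with the duality of Lemma 1(e). The composite permutes the indecomposables. On $K_0(\mathcal C)$ it induces the ring automorphism $X^\gamma\mapsto X^{-\gamma}$, $[B_s]\mapsto X^{-e_s}[B_s]$, which is the bar involution. Comparing leading terms gives $\overline{\operatorname{ch}B_w}=X^{-\mathbf L(w)}\operatorname{ch}B_w$. ∎

## 5. Folding

Let $\sigma$ be as in Theorem B. We use the following standard facts [L1, Appendix]. The group $W^\sigma$ is a Coxeter group on the elements $w_I$, where $I$ runs over the $\sigma$-orbits in $S$ with $W_I$ finite. Lengths in $W$ add along reduced expressions in these generators. In particular $\mathcal H(W^\sigma,\mathbf L)$ is defined.

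Permuting letters makes $\sigma$ an automorphism of $A$ with $\sigma\partial_s=\partial_{\sigma s}\sigma$ and $\sigma\xi_w=\pm\xi_{\sigma w}$. An orbit $I$ has a single colour, so $\sigma$ commutes with $\partial_I$. Hence $\sigma\xi_w=\xi_w$ for $w\in W^\sigma$.

An *equivariant object* is a pair $(M,\varphi)$, where $M\in\mathcal C$ and $\varphi:M\to M$ is a degree zero linear map with
$$\varphi^N=1,\qquad\varphi(fmg)=\sigma(f)\varphi(m)\sigma(g).$$
We equip $B_I$ with $\sigma\otimes\sigma$. Fix an isomorphism $\zeta\mapsto\tilde\zeta$ from the $N$th roots of unity in $k$ to those in ℂ. As in [E], $K_\sigma(\mathcal C)$ is the complexified split Grothendieck ring of equivariant objects, modulo $[M,\zeta\varphi]=\tilde\zeta[M,\varphi]$.

For $w\in W^\sigma$, let $\tau_w(M)$ be the graded trace of $\varphi$ on $V_w(M)$, with eigenvalues lifted to ℂ. Define
$$\operatorname{ch}_\sigma[M,\varphi]=\sum_{w\in W^\sigma}\tau_w(M)\,T_w\in\mathbb C\otimes\mathcal H(W^\sigma,\mathbf L).$$

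**Lemma 7.** *For each orbit $I$ with $W_I$ finite,*
$$\operatorname{ch}_\sigma(MB_I)=\operatorname{ch}_\sigma(M)\cdot X^{\mathbf L(w_I)}(1+T_{w_I}).$$

*Proof.* Consider a coset $xW_I$ with minimal element $x$ and maximal element $z$. It is the Bruhat interval $[x,z]$, and $\Omega=\{y\le z\}$ is a union of cosets. Put
$$J_z=\{m\otimes\xi_z:m\in\bar M_\Omega\}\subset\overline{MB_I}.$$
By (2), $m\otimes\xi_y=0$ for $m\in\bar M_\Omega$ and $y\notin\Omega$. So $J_z\subset V_z(MB_I)$. Also by (2), $m\otimes\xi_z$ corresponds to $(m\xi_w)_{w\in xW_I}$, up to nonzero scalars.

Filter $J_z$ by the images of $\bar M_\Omega\cap\bar M_{\le n}$. We claim that $m\otimes\xi_z\mapsto(m\xi_w)_w$ induces an isomorphism
$$\operatorname{gr}_nJ_z\cong\bigoplus_{w\in xW_I,\ \ell(w)=n}V_w(M).\tag{13}$$
By additivity it suffices to treat Bott–Samelson bimodules, using (5). The $m_i$ with $w_i\in\Omega\setminus xW_I$ give zero in $J_z$. Those with $w_i\in xW_I$ of length $n$ map to a basis of the right side. This proves (13).

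For each $s\in I$, Lemma 1(b) makes $MB_I$ a summand of a sum of shifted Bott–Samelson bimodules ending in $s$. By (7), the subspace $V_w(MB_I)$ therefore depends only on $wW_I$. Summing over all cosets, (6) and (13) give
$$\sum_z\dim V_z(MB_I)=\dim\bar M=\sum_z\dim J_z.$$
Hence $V_w(MB_I)=J_z$ for all $w\in xW_I$.

Suppose the coset meets $W^\sigma$. Then its fixed elements are exactly $x$ and $z$. The equivariant structure permutes the summands in (13) according to $\sigma$, so only these two contribute to the trace. It acts on them as $\varphi$, because $\sigma$ fixes $\xi_x$ and $\xi_z$. Taking degrees into account,
$$\tau_x(MB_I)=\tau_z(MB_I)=X^{\mathbf L(w_I)}\tau_x(M)+\tau_z(M).$$
This is the required formula. ∎

**Proof of the isomorphism in Theorem B.** Let $(M,\varphi)$ be an indecomposable equivariant object, and put $E=\operatorname{End}_{\mathcal C}(M)$. Conjugation by $\varphi$ acts on $E$. By averaging, $E^\varphi\to(E/\operatorname{rad}E)^\varphi$ is surjective, and its kernel is nilpotent. So the target has no nontrivial idempotents.

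It follows that $\varphi$ permutes the matrix factors of $E/\operatorname{rad}E$ transitively. Let $d$ be their number. On one factor, $\varphi^d$ acts as conjugation by a diagonalizable matrix, so it fixes a rank one idempotent. Each factor is therefore $k$. Thus $M=\bigoplus_yB_y\langle\gamma\rangle$, with $y$ running over one $\sigma$-orbit of size $d$.

If $d>1$, then $k^d$ contains a unit that is an eigenvector with eigenvalue $\zeta\ne1$. Lift it to an eigenvector in $E$. This gives $(M,\varphi)\cong(M,\zeta\varphi)$, so $[M,\varphi]=0$.

If $d=1$, let $\varphi'$ be another equivariant structure on $M$. The operator $h\mapsto\varphi'h\varphi^{-1}$ on $E$ is diagonalizable, so it has an invertible eigenvector. Hence $(M,\varphi')\cong(M,\zeta\varphi)$ for some $\zeta$.

For a reduced expression $w=w_{I_1}\cdots w_{I_r}$ in $W^\sigma$, the bimodule $B_{I_1}\cdots B_{I_r}$ is $B_w$ plus shifts of $B_y$ with $y<w$. So it has an equivariant summand $(B_w,+1)$ whose structure map fixes $\mathbf 1$.

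The classes $[B_w,+1]$ therefore span $K_\sigma(\mathcal C)$ over $\mathbb C[\Gamma]$. Their characters are $X^{\mathbf L(w)}T_w$ plus lower terms. So they form a basis, and $\operatorname{ch}_\sigma$ is bijective. By triangularity, products of the $[B_I]$ also span. Lemma 7 then shows that $\operatorname{ch}_\sigma$ is multiplicative. ∎

## 6. Comparison with classical Soergel bimodules

It remains to prove the last sentence of Theorem B. Take one colour, $k=\mathbb C$ and all $q_s=1$. By (10) and induction, $A$ is then commutative.

Let $R$ be the complexified polynomial ring of a real, $\sigma$-equivariant, reflection faithful realization with Cartan matrix $(c_{st})$. Put linear forms in degree 1. The map
$$R\to A,\qquad f\mapsto\sum_w(\partial_wf)(0)\,\xi_w,$$
commutes with the $\partial_s$ and sends simple roots to the $\alpha_s$. By (10) and induction, it is an algebra homomorphism.

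Write $B^R$ for classical Soergel bimodules. Since $1,\alpha_s$ is a basis of $R$ over $R^s$ and of $A$ over $A^s$, we have $A\otimes_RB^R_{\underline s}\cong B_{\underline s}$. In both $B_s^R$ and $B_s$,
$$1\otimes f=f\otimes1+\tfrac12\,\partial_s(f)\,(1\otimes\alpha_s-\alpha_s\otimes1).$$
Iterating gives left $R$-linear operators $Z_w$ on $B^R_{\underline s}$ with
$$mf=\sum_w\partial_w(f)\,Z_w(m).$$
This holds for $f\in R$, and also in $B_{\underline s}$ for $f\in A$.

The $\partial_w$ are $R$-linearly independent operators on $R$, and Bott–Samelson bimodules are free left modules. So every $R$-bimodule map between them commutes with the $Z_w$, and its base change is an $A$-bimodule map. We obtain a $\sigma$-equivariant monoidal functor $F=A\otimes_R-$ from Soergel bimodules to $\mathcal C$.

The dots, trivalent maps and braid maps used in Lemma 2 all exist over $R$ [Li]. We may therefore choose every $\phi_i$ and $\psi_i$ in the image of $F$.

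Write $F(B_w^R)=\varepsilon B_{\underline w}$, and suppose a shift of $B_y$ is a summand of it. The generator of that summand, and the coefficient of $\mathbf 1\xi_y$ in the projection to it, satisfy the hypotheses of Lemma 3 for $y$. The resulting composite $\psi_j\varepsilon\phi_i$ is defined over $R$ and is nonzero on $\mathbf 1$. So a shift of $B_y^R$ is a summand of $B_w^R$, which forces $y=w$. Hence $F(B_w^R)\cong B_w$.

The standard equivariant structure of [E] is the one that fixes $\mathbf 1$. Thus $F$ induces an isomorphism of weighted Grothendieck rings taking $[B_w^R,+1]$ to $[B_w,+1]$. By [E] and [L1], this basis is the Kazhdan–Lusztig basis after normalization. This completes the proof of Theorem B. ∎
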